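\documentclass[11pt]{amsart}

\usepackage{amsfonts, amssymb, mathtools}
\usepackage{hyperref}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}

\newcommand{\pet}{\operatorname{pet}}
\newcommand{\PET}{\operatorname{PET}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\LCT}{\operatorname{LCT}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{On the spectrum of pseudo-effective thresholds}
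\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every pseudo-effective threshold of an $n$-dimensional log canonical pair with hyperstandard coefficients is a sum of $n+1$ fractions $p/q$ with $p\leq Nq^{1-1/N}$, where $N$ is uniform. Conversely, all such sums are thresholds in bounded dimension. The same holds for log canonical thresholds of singular pairs. It follows that all these thresholds are thresholds of monomial ideals in a bounded number of variables.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec: introduction}

Several basic theorems of birational geometry restrict the values that a threshold can take in a fixed dimension. The model is the theorem of Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX14}: log canonical thresholds satisfy the ascending chain condition (ACC), and they accumulate only at thresholds of lower dimension.

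\medskip

The global counterpart of the log canonical threshold is the pseudo-effective threshold, or the negative of Fujita's Kodaira energy \cite{Fuj92, Fuj96}. For a projective lc pair $(X,\Delta)$ and a nef and big Cartier divisor $M$, it is
\[
\pet(X,\Delta;M)\coloneqq\inf\{t\geq 0\mid K_X+\Delta+tM\text{ is pseudo-effective}\}.
\]
Fujita asked for the structure of the set of these numbers, which he called the spectrum. It satisfies the ACC by \cite{DiC16, DiC17, HL17}. Han and Li \cite{HL18} proved that its $k$-th accumulation points in dimension $n$ come from numerically trivial generalized pairs of dimension at most $n-k$, and Li \cite{Li18} bounded them by $n-k+1$ when $M$ is ample.

\medskip

These theorems concern the order and the topology of the spectrum. They leave open which numbers belong to it. Explicit descriptions are available in low dimension, for instance for log canonical thresholds of plane curves \cite{Kuw99}, and gaps of thresholds of surfaces are computed in \cite{HS26}. In any dimension, \cite{LMX24} studies the shape of the set of log canonical thresholds close to an accumulation point. We answer the following question.

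\begin{question}\label{que: main}
Which sets of real numbers consist of thresholds of pairs of bounded dimension?
\end{question}

Fix $r\in\Nn$ and consider the hyperstandard set
\[
\Phi_r\coloneqq\Big\{1-\frac{j}{rm}\ \Big|\ j\in\{0,\ldots,r\},\ m\in\Nn\Big\}.
\]
The set $\Phi_1$ consists of the standard coefficients, and any finite set of rational coefficients lies in some $\Phi_r$. Let $\PET_n(\Phi_r)$ be the set of all $\pet(X,\Delta;M)$ as above with $\dim X=n$ and the coefficients of $\Delta$ in $\Phi_r$. Let $\LCT_n(\Phi_r)$ be the set of log canonical thresholds of non-zero effective $\Qq$-Cartier Weil divisors on $n$-dimensional lc pairs with coefficients in $\Phi_r$. On the arithmetic side, put
\[
\Sigma_N\coloneqq\Big\{\frac pq\ \Big|\ p\in\Zz_{\geq0},\ q\in\Nn,\ p\leq Nq^{1-1/N}\Big\},
\]
and let $E_{k,N}$ be the set of sums of $k$ elements of $\Sigma_N$. The set $\Sigma_N$ contains the unit fractions, and like them it accumulates only at $0$. So the elements of $E_{k,N}$ are a kind of Egyptian fractions.

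\begin{theorem}\label{thm: main}
For any $n,r\in\Nn$ there is $N\in\Nn$ such that
\[
\PET_n(\Phi_r)\cup\LCT_{n+1}(\Phi_r)\subseteq E_{n+1,N}.
\]
\end{theorem}

The number of summands is optimal. For the coordinate hyperplanes $H_j\subset\Pp^n$ we have
\[
\pet\Big(\Pp^n,\sum_{j=0}^n\big(1-\tfrac1{q_j}\big)H_j;H_0\Big)=\sum_{j=0}^n\frac1{q_j}.
\]
These numbers have $0$ as an $(n+1)$-th accumulation point, while $E_{n,N}$ has no such point. Theorem \ref{thm: main} says that every threshold looks like this example, once the numerators are allowed to grow. It also has a converse, which completes the answer to Question \ref{que: main}.

\begin{theorem}\label{thm: characterization}
For a set $S\subseteq\Rr_{>0}$, the following are equivalent.
\begin{enumerate}
\item $S\subseteq\PET_n(\Phi_r)$ for some $n$ and $r$.
\item For some $n$ and $r$, each element of $S$ is the log canonical threshold of an ideal on an $n$-dimensional lc pair with coefficients in $\Phi_r$.
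\item $S\subseteq E_{k,N}$ for some $k$ and $N$.
\item For some $n$, each element of $S$ is the log canonical threshold of a monomial ideal in $\Cc[x_1,\ldots,x_n]$.
\item For some $n$, each element of $S$ is $\pet(X,\Delta;M)$ for a smooth projective toric $n$-fold $X$, a reduced toric divisor $\Delta$ and a nef and big Cartier divisor $M$.
\end{enumerate}
\end{theorem}

Thus, up to a bounded increase of the dimension, neither singularities nor non-toric geometry produce any new threshold, and the local and global spectra coincide.

\medskip

The idea of the proof is to study accumulation at every scale. A threshold $c$ may be much closer to a fraction $p/q$ than any power of $1/q$, even though $q$ is itself large. We show that then $c\geq p/q$, and that $p/q$ is a threshold of lower dimension if $c\neq p/q$. Each such drop of dimension accounts for one summand in Theorem \ref{thm: main}. The scales are the convex subrings of an ultrapower of $\Rr$; ultrapowers were brought to the study of thresholds in \cite{dFM09}. At the smallest scale, our two statements are the ACC and the accumulation theorem. Our induction follows the pattern of \cite{MP04}, \cite[\S 11]{HMX14} and \cite{HL18}.

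\medskip

At the other scales, the boundedness of $\epsilon$-lc Fano varieties \cite{Bir21} is not enough. We need their Fano indices to be bounded by a power of $1/\epsilon$ (Theorem \ref{thm: index}). Polynomial bounds for anticanonical volumes and for effective birationality were recently obtained by Bie, Du and Yu \cite{BDY26}. Proposition \ref{prop: alpha} and Lemma \ref{le: volume} are estimates of the same kind. We prove them in the form that we use and claim no priority for them. The recurrence which then bounds the Fano index appears for surfaces in \cite{Bie26}.

\medskip

One consequence of Theorem \ref{thm: main} is a quantitative form of the ACC.

\begin{proposition}\label{prop: gaps}
Let $S=\PET_n(\Phi_r)\cup\LCT_{n+1}(\Phi_r)$. There is $N'\in\Nn$, depending only on $n$ and $r$, with the following properties.
\begin{enumerate}
\item For all integers $p$ and $q\geq2$, the interval $(\frac pq-q^{-N'},\frac pq)$ does not meet $S$.
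\item For $0<\delta\ll1$, the $\delta$-neighborhood of $S$ has measure at most $\delta^{1/N'}$.
\end{enumerate}
\end{proposition}

Our constants are not explicit. We also do not determine the spectrum in any one dimension, and we say nothing on the precise upper bound in Fujita's log spectrum conjecture \cite[(3.7)]{Fuj96}.

\medskip

Section \ref{sec: preliminaries} fixes notation and states the results that we quote. Section \ref{sec: spectrum} bounds the Fano index, then proves Theorems \ref{thm: main} and \ref{thm: characterization}, and ends with the proof of Proposition \ref{prop: gaps}.

\section{Preliminaries}\label{sec: preliminaries}

The ground field is $\Cc$, and $\Nn=\{1,2,\ldots\}$. Weil divisors have integer coefficients. We write $a(E,X,B)$ for the log discrepancy. A variety $X$ projective over $U$ is of Fano type over $U$ if there is a klt pair $(X,\Theta)$ with $\Theta$ big over $U$ and $K_X+\Theta\sim_{\Qq,U}0$.

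\subsection{Generalized polarized pairs}
We use the generalized polarized pairs of \cite{BZ16} in the form $(X,B+cM)$. Here $c>0$ is a real number and $M=f_*\tilde M$, where $\tilde M$ is a nef \emph{Cartier} divisor on a resolution $f\colon\tilde X\to X$. The variety $X$ is projective unless $\tilde M=0$. We write g-lc and g-klt for generalized lc and generalized klt, and $M\equiv0$ means $\tilde M\equiv0$. The pair is \emph{Calabi--Yau} if it is projective and g-lc, and $K_X+B+cM\equiv0$.

If $X$ is $\Qq$-factorial, then $f^*M-\tilde M$ is effective and exceptional by the negativity lemma. We denote its coefficient along a divisor $S$ by $\ord_S(M)$. In this case $\tilde M\equiv0$ if and only if the $\Qq$-Cartier divisor $M$ is numerically trivial.

\subsection{Generalized adjunction}\label{subsec: adjunction}
Let $(X,B+cM)$ be g-lc with $X$ $\Qq$-factorial and klt, and write $B=\sum b_jB_j$. Let $S$ be the normalization of a component of $\lfloor B\rfloor$. Adjunction gives a g-lc pair $(S,B_S+cM_S)$ whose nef part is the restriction of $c\tilde M$. The coefficient of a prime divisor $P$ in $B_S$ is $1$ or has the form
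\begin{equation}\label{eq: coefficients}
1-\frac{1-\sigma}{m},\qquad \sigma=\sum k_jb_j+kc\leq1,\qquad m\in\Nn,\quad k_j,k\in\Zz_{\geq0}.
\end{equation}
If $P$ lies in another component $B_j$, then its coefficient has this form with $k_j>0$. If $P$ appears in the restriction of $f^*M-\tilde M$, then its coefficient has this form with $k>0$. See \cite[Remark 4.8, Proposition 4.9]{BZ16} and \cite[\S 2.2]{HL18}.

\begin{definition}
A \emph{mark} on $(X,B+cM)$ is a divisor $G$ which is either $M$ or a component $B_j$ with $b_j<1$. A Calabi--Yau pair $(T,B_T+cM_T)$ is \emph{derived} from the marked pair if
\begin{enumerate}
\item $1\leq\dim T<\dim X$,
\item each coefficient of $B_T$ is $1$ or of the form \eqref{eq: coefficients},
\item when $G=B_j$, some coefficient has $k_j>0$, and
\item when $G=M$, either $M_T\not\equiv0$ or some coefficient has $k>0$.
\end{enumerate}
\end{definition}

\subsection{MMP for generalized polarized pairs}\label{subsec: MMP}
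We need three facts from \cite[Lemmas 4.4--4.6]{BZ16}, in the form given in \cite[\S 2.3]{HL18}.

First, a g-lc pair has a crepant model whose underlying variety is $\Qq$-factorial and klt, whose new boundary components have coefficient $1$, and which has $\lfloor B\rfloor\neq0$ unless it is g-klt. We call it a dlt modification.

Second, let the pair be g-lc with $X$ $\Qq$-factorial and klt. An exceptional divisor of generalized log discrepancy less than $1$ is extracted by an extremal contraction $Y\to X$ with $Y$ $\Qq$-factorial and klt.

Third, let the pair be Calabi--Yau with $X$ $\Qq$-factorial and klt, and let $G\not\equiv0$ be a mark. An MMP with scaling for $K_X+B+cM-tG\equiv-tG$, where $0<t\ll1$, ends with a Mori fibre space on which $G$ is relatively ample. We call it a $(-G)$-MMP. Its steps are crepant for the pair, and all its varieties are $\Qq$-factorial and klt.

\medskip

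The next lemma collects reductions that are used in \cite[\S 11]{HMX14} and \cite[\S 3]{HL18}.

\begin{lemma}\label{le: derived}
Let $(X,B+cM)$ be g-lc with a mark $G$, where $X$ is $\Qq$-factorial and klt of dimension at least $2$. A derived pair exists in each of the following cases.
\begin{enumerate}
\item There is an exceptional g-lc place $S$ with $\ord_S(G)>0$.
\item The pair is Calabi--Yau, $G\not\equiv0$, and a $(-G)$-MMP ends with a Mori fibre space whose base is not a point.
\item The pair is Calabi--Yau but not g-klt, and $G\not\equiv0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with an observation. Let $S$ be the normalization of a component of $\lfloor B\rfloor$, and let $T$ be a general fibre of a contraction of $S$. Suppose that $\dim T>0$, that $G|_T$ is ample and that $(K_X+B+cM)|_T\equiv0$. Then adjunction and restriction give a derived pair on $T$. Indeed, if $G=B_j$, then $B_j|_S$ has a horizontal component. If $G=M$ and $M_T\equiv0$, then by the negativity lemma the divisor on $S$ induced by $f^*M-\tilde M$ has a horizontal component.

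In (1), extract $S$ by an extremal contraction. The transform of $G$ is ample over $X$, so the observation applies. In (2), take a general fibre of the Mori fibre space. In (3), pass to a dlt modification, choose a component $S$ of $\lfloor B\rfloor$, and run a $(-G)$-MMP. If some step contracts $S$, then $G$ is ample on the fibres of that step, and the observation applies. Otherwise, by (2), we may assume that $S$ survives on a variety of Picard number one. The observation then applies with $T=S$.
\end{proof}

\subsection{A collection of relevant results}

\begin{theorem}[{\cite[Theorems 1.5, 1.6]{BZ16}}]\label{thm: ACC}
Fix the dimension, and a DCC set containing the coefficients of the boundary and of the nef part, the latter being a combination of nef Cartier divisors. Then the generalized lc thresholds of nef Cartier parts form an ACC set. For Calabi--Yau pairs, the coefficients of the boundary and of the numerically non-trivial nef parts lie in a finite set.
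\end{theorem}

\begin{theorem}[Birkar]\label{thm: Birkar}
Fix $n\in\Nn$.
\begin{enumerate}
\item Canonical Fano varieties of dimension at most $n$ form a bounded family.
\item There is $l\in\Nn$ with the following property. Let $Y$ be $\Qq$-factorial, of dimension at most $n$ and of Fano type over $U$. Let $(Y,B)$ be lc with $K_Y+B\sim_{\Qq,U}0$, and let $E\leq B$ be reduced or zero. Then, over a neighborhood of any given point of $U$, there is $\Lambda\geq E$ such that $(Y,\Lambda)$ is lc and $l(K_Y+\Lambda)\sim0$.
\item For $\epsilon_0>0$ there is $m\in\Nn$ with the following property. Let $Y$ be a projective $\epsilon_0$-lc $n$-fold, and let $H\geq0$ be a nef and big $\Rr$-divisor whose non-zero coefficients are at least $1$. If $H-K_Y$ is pseudo-effective, then $|mH|$ defines a birational map.
\end{enumerate}
\end{theorem}

Part (1) is in \cite[Theorem 1.1]{Bir21}. Part (2) is \cite[Theorems 1.7, 1.8]{Bir19}, applied on the outcome of a $-(K_Y+E)$-MMP over $U$ and pulled back to $Y$. Part (3) is in the general form of \cite[Theorem 1.1]{Bir23a}, stated after that theorem and proved in \cite[\S 4]{Bir23a}.

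\begin{theorem}[{Weak semistable reduction, \cite[Theorems 0.3, 2.1]{AK00}}]\label{thm: AK}
Consider a surjective morphism of projective varieties with geometrically integral generic fibre, and a proper closed subset of its source. After an alteration of the base and a modification of the main component, it becomes a toroidal morphism $(\cY,\partial\cY)\to(S,\partial S)$ of strict toroidal embeddings, flat with reduced fibres, such that $S$ is smooth and $\partial\cY$ contains the preimage of the subset.
\end{theorem}

\begin{theorem}[{Canonical bundle formula, \cite[Theorem 0.2]{Amb04}}]\label{thm: cbf}
Let $X\to Z$ be a contraction of normal projective varieties. Let $B\geq0$ be a $\Qq$-divisor such that $K_X+B\sim_\Qq0$ and $(X,B)$ is klt over the generic point of $Z$. On every sufficiently high resolution $Z'\to Z$ we have $K_{Z'}+B_{Z'}+J\sim_\Qq0$, where $J$ is nef and the push-forward of $B_{Z'}$ to $Z$ is effective. For each prime divisor $P$ over $Z$, the number $a(P,Z',B_{Z'})$ is the least log discrepancy, for $(X,B)$, of a divisorial valuation extending $\ord_P$.
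\end{theorem}

For a klt Fano variety $X$, let $\alpha(X)$ be the infimum of the numbers $\lct(X,0;D)$ with $0\leq D\sim_\Qq-K_X$. It is at most the stability threshold, so \cite[Theorem 1.5]{XZ21} gives the following.

\begin{theorem}\label{thm: XZ}
On a klt Fano $n$-fold $X$, the Cartier index of a $\Qq$-Cartier Weil divisor at any one point is at most $(n+1)^n/\big(\alpha(X)^n(-K_X)^n\big)$.
\end{theorem}

\begin{theorem}[{\cite[18.22, 18.24]{Fli92}}]\label{thm: components}
Let $(X,\sum b_jB_j)$ be an $n$-dimensional lc pair. The coefficients of any $\Qq$-Cartier Weil divisors $B_j$ with a common point have sum at most $n$. If $X$ is $\Qq$-factorial and projective with $\rho(X)=1$, and $-(K_X+\sum b_jB_j)$ is nef, then $\sum b_j\leq n+1$.
\end{theorem}

\section{The spectrum of pseudo-effective thresholds}\label{sec: spectrum}

\subsection{A polynomial bound for Fano indices}\label{subsec: index}

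In this subsection $0<\epsilon\leq\frac12$. The letters $C$ and $N$ denote positive integers that depend only on $n$ and may grow from line to line.

\begin{theorem}\label{thm: index}
Let $X$ be a $\Qq$-factorial $\epsilon$-lc Fano $n$-fold, and let $D$ be a Weil divisor with $-K_X\equiv qD$ and $q>0$. Then $q\leq\epsilon^{-N}$.
\end{theorem}

A divisorial valuation is one of the form $v=\lambda\ord_E$ with $\lambda\in\Qq_{>0}$. For a rational $m$-canonical form $\Omega$, put
\[
a(v,\Omega)\coloneqq\lambda\big(1+\tfrac1m\ord_E\Omega\big),
\]
and let $a(v,\Omega)=0$ for the trivial valuation. We have $a(v,g\Omega)=a(v,\Omega)+v(g)/m$. By the Hurwitz formula, $a(v,\Omega)$ does not change when $v$ is extended to a finite extension of the function field. If $B\sim_\Qq-K_X$, choose a form $\Omega_B$ with $\Div\Omega_B=-mB$. Then $a(v,B)\coloneqq a(v,\Omega_B)$ equals $\lambda\,a(E,X,B)$.

Let $K$ be a function field with a divisorial valuation $w$, or let $K=\Cc$ with the trivial valuation $w$. For $u\in\Qq^d$, the Gauss valuation $w_u$ on $K(x)=K(x_1,\ldots,x_d)$ is given by
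\[
w_u\Big(\sum p_\nu x^\nu\Big)=\min_\nu\big(w(p_\nu)+\langle\nu,u\rangle\big).
\]
Choose a top form $\omega_0$ of $K$ with $a(w,\omega_0)=0$, and put
\[
\omega_x\coloneqq\omega_0\wedge d\log x_1\wedge\cdots\wedge d\log x_d.
\]
The lc places of a simple normal crossing pair are its monomial valuations. Hence, for a divisorial valuation $v$ extending $w$ on a finite extension of $K(x)$,
\begin{equation}\label{eq: Gauss}
a(v,\omega_x)\geq0,\quad\text{with equality exactly when $v|_{K(x)}$ is a Gauss valuation.}
\end{equation}

We work in the following setting.

\begin{quote}
($\star$) $X\to Z$ is a contraction of normal projective varieties with $\dim X\leq n$ and $d=\dim X-\dim Z>0$. The variety $X$ is canonical, and $-K_X$ is ample over $Z$. We put $K=\Cc(Z)$ and let $F$ be the generic fibre. If $\dim Z>0$, then $w=\ord_P$ for a prime divisor $P$ over $Z$. If $Z$ is a point, then $w$ is trivial.
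\end{quote}

The next lemma combines two known ideas: an lc place is an lc place of a bounded complement \cite{BLX22}, and bounded families can be made toroidal \cite{Bir23b}.

\begin{lemma}\label{le: coordinates}
In the setting $(\star)$, let $(X,B)$ be lc with $B\sim_\Qq-K_X$, and let $v$ be a divisorial valuation extending $w$. If $Z$ is a point, assume that $a(v,B)=0$. Otherwise, assume that $(X,B)$ is klt and that $v$ minimizes $a(\cdot,B)$ among the divisorial extensions of $w$.

Then there are an extension $K'/K$ of degree at most $C$, an extension of $v$ to $K'(F)$, and algebraically independent $x_1,\ldots,x_d\in K'(F)$ such that $v|_{K'(x)}$ is a Gauss valuation and each $x_i$ is a quotient of two sections of $-CK_F$ over $K'$.
\end{lemma}
\begin{proof}
Write $v=\lambda\ord_E$.

\medskip

\noindent Step 1. We construct an $l$-canonical form $\Omega$, with $l$ as in Theorem \ref{thm: Birkar}, such that
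\begin{enumerate}
\item[(i)] $a(v,\Omega)=0$,
\item[(ii)] $a(v',\Omega)\geq0$ whenever $v'|_K$ is a non-negative multiple of $w$, and
\item[(iii)] the divisor of $\Omega$ on $F$ is $-l\Lambda_F$ with $\Lambda_F\geq0$.
\end{enumerate}

Suppose that $Z$ is a point. For $0<t\ll1$, the pair $(X,(1-t)B)$ is klt and log Fano, and $E$ has log discrepancy less than $1$ for it. By \cite{BCHM10}, there is a $\Qq$-factorial model $Y\to X$ of Fano type on which $E$ is a divisor and which has no other exceptional divisor. Theorem \ref{thm: Birkar}(2) gives $\Lambda\geq E$, and we take $\Omega$ with divisor $-l\Lambda$.

Suppose that $\dim Z>0$. Let $U$ be a smooth model of $K$ on which $P=\Div(s)$. We freely shrink $U$ around the generic point of $P$. Let $W$ be a log resolution of the situation which is projective over $U$, maps to $X$ and contains $E$. Let $B_W$ be the crepant transform of $B$ plus $a(v,B)\Div(s)$. By the minimality of $v$, its coefficients are at most $1$, and that of $E$ is $1$. Obtain $\Delta_W$ from $B_W$ by raising the coefficients of all divisors over $P$ to $1$, and those of all horizontal exceptional divisors to a number slightly less than $1$. Then
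\[
K_W+\Delta_W\sim_\Qq G\coloneqq\Delta_W-B_W\geq0,
\]
the horizontal part of $G$ is exceptional over $F$, and $E\not\subseteq\Supp G$. For $0<t\ll1$, the boundary $\Delta_W-t\Div(s)$ is klt and big over $U$. By \cite{BCHM10}, a $G$-MMP over $U$ ends with a model $Y$ on which $G_Y$ is semi-ample over $U$, and it contracts only components of $G$. Since $G$ has Iitaka dimension zero on the generic fibre, $G_Y$ is vertical. Since $G_Y$ does not contain $E$, Zariski's lemma gives $G_Y=0$. Thus $Y$ is of Fano type over $U$, the pair $(Y,B_Y)$ is lc, $K_Y+B_Y\sim_\Qq0$ and $B_Y\geq E$. We conclude by Theorem \ref{thm: Birkar}(2) as before.

\medskip

\noindent Step 2. We find the functions $x_i$.

By Theorem \ref{thm: Birkar}(1) and (iii), the couple $(F,\Supp\Lambda_F)$, embedded by a fixed multiple of $-K_F$, is a $K$-point of a fixed scheme of finite type. Apply Theorem \ref{thm: AK} to the universal family and use Noetherian induction on the base. We obtain finitely many morphisms $(\cY,\partial\cY)\to(S,\partial S)$ with the following property. For one of them, and for some $K'/K$ of degree at most $C$, there is a $K'$-point of $S\setminus\partial S$ whose fibre $\cY_{K'}$ has a birational morphism to $F_{K'}$, and $\partial\cY$ contains the preimage of $\Supp\Lambda_F$.

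Extend $v$ to $K'(F)$, and let $R$ be the valuation ring of $v|_{K'}$. The $K'$-point extends to an $R$-point of $S$. The pull-back $\cY_R$ is proper and flat over $R$, with normal generic fibre and reduced special fibre, so it is normal. Let $y\in\cY_R$ be the center of $v$.

Let $\partial^h$ be the horizontal part of $\partial\cY$. The sheaf of relative logarithmic $d$-forms is $\omega_{\cY/S}(\partial^h)$. On each member of a fixed finite open cover of $\cY$, it is generated by some $d\log x_1\wedge\cdots\wedge d\log x_d$, where the $x_i$ are invertible away from $\partial\cY$. Choose a member containing the image of $y$, and restrict its functions $x_i$ to $\cY_{K'}$. They are algebraically independent. They come from a finite list, so their polar divisors on $F_{K'}$ have bounded degree. Hence they are quotients of sections of $-CK_F$.

We claim that $g\coloneqq\Omega/\omega_x^{\otimes l}$ is regular at $y$. By normality, it suffices to consider the prime divisors through $y$. Since $F$ is canonical, the poles of $\Omega$ on $\cY_{K'}$ lie in $\partial^h$, and they have order at most $l$ by (ii). So $g$ has no horizontal pole through $y$. At the generic point of a component of the special fibre through $y$, the scheme $\cY_R$ is smooth over $R$ and $\bigwedge d\log x_i$ generates the relative canonical sheaf. So $a(\cdot,\omega_x)$ vanishes at that component, and $g$ has no pole there by (ii). This proves the claim.

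Now $0=a(v,\Omega)=a(v,\omega_x)+v(g)/l\geq a(v,\omega_x)$, and we conclude by \eqref{eq: Gauss}.
\end{proof}

\begin{lemma}\label{le: Dirichlet}
In the setting $(\star)$, let $(X,B)$ be $\epsilon$-lc with $B\sim_\Qq-K_X$.
\begin{enumerate}
\item If $Z$ is a point and $0\leq D\sim_\Qq-K_X$, then $(X,(1-t)B+tD)$ is klt for $0\leq t\leq\epsilon^N$.
\item If $\dim Z>0$, then $a(v,B)\geq\epsilon^N$ for every divisorial valuation $v$ extending $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), let $t$ be the least value for which the pair is not klt. We may assume that it exists and is at most $\frac12$, and we let $v$ be an lc place of this pair. In (2), let $v$ be a minimizer; one exists on a log resolution. Apply Lemma \ref{le: coordinates} to $(1-t)B+tD$ in the first case and to $B$ in the second. We write $w$ also for $v|_{K'}$, so that $v|_{K'(x)}=w_u$ for some $u\in\Qq^d$. By B\'ezout's theorem, $[K'(F):K'(x)]\leq C$. We use the maximum norm on $\Qq^d$.

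\medskip

\noindent Step 1. Let $0\leq\Delta\sim_\Qq-K_X$ and $u'\in\Qq^d$. We show that some extension $v'$ of $w_{u'}$ to $K'(F)$ satisfies
\begin{equation}\label{eq: Lipschitz}
|a(v',\Delta)-a(v,\Delta)|\leq C|u'-u|.
\end{equation}

Write $\Omega_\Delta=g\,\omega_x^{\otimes m}$. By \eqref{eq: Gauss}, we have $a(v',\Delta)=v'(g)/m$ for every extension $v'$ of a Gauss valuation. As $\Delta\geq0$, the divisor of zeros of $g$ on $F_{K'}$ is at most $m$ times the sum of the zeros and poles of the $x_i$. So $g$ is a quotient of two sections of $-CmK_F$. Let $\sum p_j(x)T^j$ be the irreducible polynomial over $K'$ that vanishes at $(x,g)$. By B\'ezout's theorem, $\deg p_j\leq Cm$. Therefore
\[
|w_{u'}(p_j)-w_u(p_j)|\leq Cm|u'-u|
\]
for the non-zero $p_j$. The values of $g$ at the extensions of $w_{u'}$ are, up to sign, exactly the slopes of the Newton polygon of this polynomial for $w_{u'}$. When $u$ is replaced by $u'$, each slope changes by at most $2Cm|u'-u|$. This proves \eqref{eq: Lipschitz}.

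\medskip

\noindent Step 2. We approximate $u$ by a vector with small denominator.

In (1), rescale $v$ so that $|u|=1$. Step 1 with $u'=0$ gives $a(v,D)\geq-C$. Since $(1-t)a(v,B)+t\,a(v,D)=0$, we get $a(v,B)\leq2Ct$. So in both cases it remains to bound $a(v,B)$ from below.

Let $Q\geq2$ be an integer. By Dirichlet's theorem, there are $1\leq q\leq Q^d$ and $u'\in\frac1q\Zz^d$ with $|u'-u|\leq\frac1{qQ}$. Take $v'$ from Step 1 for $\Delta=B$. It is non-trivial, since $u'\neq0$ in case (1). The degrees $[K':K]$ and $[K'(F):K'(x)]$ are bounded, so the restriction of $v'$ to $\Cc(X)$ is $\lambda'\ord_{E'}$ with $\lambda'\geq\frac1{Cq}$. Hence
\[
\frac{\epsilon}{Cq}\leq a(v',B)\leq a(v,B)+\frac{C}{qQ}.
\]
With $Q=\lceil2C^2/\epsilon\rceil$, this gives $a(v,B)\geq\epsilon/(2CQ^d)$.
\end{proof}

\begin{proposition}\label{prop: alpha}
Let $X$ be a $\Qq$-factorial projective variety of Fano type of dimension at most $n$. Let $B$ and $D$ be effective $\Qq$-divisors, both $\Qq$-linearly equivalent to $-K_X$, and suppose that $(X,B)$ is $\epsilon$-lc. Then $(X,(1-t)B+tD)$ is lc for $0\leq t\leq\epsilon^N$.
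\end{proposition}
\begin{proof}
We use induction on $n$. On a $\Qq$-factorial terminalization of $X$, the crepant transforms of $B$ and $D$ are effective, and the variety is still of Fano type. The steps of a $K_X$-MMP are crepant for both pairs. So we may assume that $X$ is terminal and has a Mori fibre space structure $X\to Z$.

Apply Lemma \ref{le: Dirichlet}(1) to a general fibre. It gives a rational number $t_1\geq\epsilon^N$ such that $D'\coloneqq(1-t_1)B+t_1D$ is klt over the generic point of $Z$. We are done if $Z$ is a point. Otherwise, Theorem \ref{thm: cbf} gives
\[
K_{Z'}+B_{Z'}+J\sim_\Qq0,\qquad K_{Z'}+D'_{Z'}+J'\sim_\Qq0
\]
on a resolution $\pi\colon Z'\to Z$. By Lemma \ref{le: Dirichlet}(2), the coefficients of $B_{Z'}$ are at most $1-\delta$, where $\delta=\epsilon^N$.

The variety $Z$ is $\Qq$-factorial and of Fano type \cite[Lemma 2.8]{PS09}. Hence we can write $K_{Z'}+\Theta+H\sim_\Qq0$ with $H$ ample and $\pi_*\Theta\geq0$. We may choose $Z'$ so that the union of the supports of $B_{Z'}$, $D'_{Z'}$ and $\Theta$ has simple normal crossings. For rational $0<s\ll1$, take general effective divisors $J_s\sim_\Qq(1-s)J+sH$ and $J'_s\sim_\Qq(1-s)J'+sH$ with small coefficients, and put
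\[
B_s=(1-s)B_{Z'}+s\Theta+J_s,\qquad D_s=(1-s)D'_{Z'}+s\Theta+J'_s.
\]
These are the crepant transforms of effective divisors on $Z$ that are $\Qq$-linearly equivalent to $-K_Z$, and the first of them is $\frac\delta2$-lc. By induction, $(1-t_2)B_s+t_2D_s$ has coefficients at most $1$, where $t_2$ is a fixed power of $\delta/2$. Letting $s\to0$, we see that $(Z',(1-t_2)B_{Z'}+t_2D'_{Z'})$ is sub-lc.

Let $v$ be a divisorial valuation of $\Cc(X)$. If it restricts to some $\ord_P$ on $\Cc(Z)$, then
\[
(1-t_2)a(v,B)+t_2a(v,D')\geq(1-t_2)a(P,Z',B_{Z'})+t_2a(P,Z',D'_{Z'})\geq0.
\]
If it is trivial on $\Cc(Z)$, then both terms on the left are positive. So the assertion holds for $t=t_1t_2$, and hence for all smaller $t$.
\end{proof}

\begin{lemma}\label{le: volume}
An $\epsilon$-lc Fano $n$-fold $X$ has $(-K_X)^n\geq\epsilon^n/C$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm: Birkar}(2), there is an lc pair $(X,\Lambda)$ with $l(K_X+\Lambda)\sim0$. Let $\pi\colon Y\to X$ be a $\Qq$-factorial model extracting exactly the divisors $E$ with $a(E,X,0)<1/l$. Then $Y$ is $\frac1l$-lc and $-K_Y$ is big. For each such $E$, the number $a(E,X,\Lambda)$ lies in $\frac1l\Zz\cap[0,\frac1l)$, so it is zero. Thus $\ord_E(\pi^*\Lambda)=a(E,X,0)\geq\epsilon$. Theorem \ref{thm: Birkar}(3) now applies to $H=\frac l\epsilon\pi^*\Lambda$ with $\epsilon_0=1/l$, and gives $(mH)^n\geq1$.
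\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: index}]
Apply Proposition \ref{prop: alpha} with $B$ general. It gives $\alpha(X)\geq\epsilon^N$. By Lemma \ref{le: volume} and Theorem \ref{thm: XZ}, the Cartier index of $D$ at each point is at most $\iota\coloneqq\epsilon^{-N}$.

The function $\chi(m)\coloneqq\chi(X,\Oo_X(mD))$ on $\Zz$ is a quasi-polynomial. Write it as $\sum_\zeta P_\zeta(m)\zeta^m$, where $\zeta$ runs over roots of unity and $\deg P_\zeta\leq n$. We claim that $P_\zeta=0$ if $\zeta$ has order greater than $\iota$. For any $x\in X$, some large multiple $j$ of the index of $D$ at $x$ satisfies $\zeta^j\neq1$, and $jD$ has a section that does not vanish at $x$. So the ring $\bigoplus_mH^0(X,mD)$ is finite over a subring generated by finitely many elements of degrees $j$ with $\zeta^j\neq1$. Its Hilbert series therefore has no pole at $\zeta^{-1}$, which proves the claim.

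It follows that $\chi$ satisfies a monic linear recurrence of order $\ell\leq(n+1)\iota^2$. Kawamata--Viehweg vanishing gives $\chi(0)=1$, and $\chi(-j)=0$ for $0<j<q$. If $q>\ell$, the recurrence would force $\chi(0)=0$. Hence $q\leq\ell$.
\end{proof}

\subsection{A characterization of the spectrum}\label{subsec: characterization}

Fix $r$ and write $\Phi=\Phi_r$. For $c>0$, let $\Phi(c)$ be the set of numbers
\begin{equation}\label{eq: Phi(c)}
1-\frac{j/r-kc}{m}\leq1,\qquad j\in\{0,\ldots,r\},\quad m\in\Nn,
\end{equation}
with $k\in\Nn$. The same formula with $k=0$ gives $\Phi$. If all $b_j$ lie in $\Phi\cup\Phi(c)$, then so does the number \eqref{eq: coefficients}. It lies in $\Phi(c)$ if $k>0$, or if $k_j>0$ for some $b_j\in\Phi(c)$. This is because a sum $\sigma\leq1$ has at most one term with $m\geq2$, unless it is $\frac12+\frac12$.

A \emph{witness} for $c>0$ is a Calabi--Yau pair $(X,B+cM)$ with coefficients in $\Phi\cup\Phi(c)$, such that $M\not\equiv0$ or some coefficient lies in $\Phi(c)$. Put
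\[
\cN_0\coloneqq\{1-b\mid b\in\Phi\},\qquad \cN_n\coloneqq\cN_0\cup\{c\mid c\text{ has a witness of dimension}\leq n\}.
\]
These are the sets $N_n(I)$ of \cite{HL18} for $I=\frac1r\Zz\cap[0,1]$. They satisfy the ACC \cite[Lemma 3.6]{HL18}, so they are bounded. The following properties are essentially in \cite{HMX14, HL17, HL18}.

\begin{lemma}\label{le: N}
Let $n\geq1$.
\begin{enumerate}
\item If $c$ has a witness of dimension at most $n$ which is not g-klt, then $c\in\cN_{n-1}$.
\item Each $c\in\cN_n\setminus\cN_{n-1}$ has an $n$-dimensional g-klt witness which is $\Qq$-factorial of Picard number one.
\item Let $X$ be $\Qq$-factorial and klt of dimension $n$. Let $B(t)$ be a divisor whose coefficients are functions $1-(j/r-kt)/m$ as in \eqref{eq: Phi(c)}, with $k\geq0$. If $t_0>0$ is the largest $t$ for which $(X,B(t)+tM)$ is g-lc, then $t_0\in\cN_{n-1}$.
\item $\PET_n(\Phi)\cup\LCT_{n+1}(\Phi)\subseteq\cN_n$.
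\end{enumerate}
\end{lemma}
\begin{proof}
If $1\in\Phi(c)$, then $c\in\cN_0$. Otherwise, any component with coefficient in $\Phi(c)$ can serve as a mark. A pair derived from such a mark, or from the mark $M$, is a witness. So for witnesses of dimension at least $2$, parts (1) and (2) follow from Lemma \ref{le: derived}(2),(3) after a dlt modification. A one-dimensional witness lives on $\Pp^1$. If it has a coefficient $1$ and $1\notin\Phi(c)$, then the remaining terms of $\deg(B+cM)$ have sum $1$, and this sum lies in $\Phi(c)$, which is absurd. This proves (1) and (2).

In (3), there is a g-lc place $S$ at $t_0$ whose generalized log discrepancy strictly decreases with $t$. If $S$ is a divisor on $X$, then $1\in\Phi(t_0)$. Otherwise we apply Lemma \ref{le: derived}(1).

For (4), first let $c=\lct(X,\Delta;D)>0$. The divisor $D$ contains no lc center of $(X,\Delta)$. So its pull-back to a dlt modification is its strict transform, and (3) applies.

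Next let $c=\pet(X,\Delta;M)>0$. We may assume that $X$ is $\Qq$-factorial and klt. For $0<t<c$, a $(K_X+\Delta+tM)$-MMP ends with a Mori fibre space $Y\to Z$ \cite[Lemma 4.4]{BZ16}. Here $M_Y$ is ample over $Z$, and $K_Y+\Delta_Y+t'M_Y\equiv_Z0$ for some $t'\in(t,c]$. By Theorem \ref{thm: ACC}, if $t$ is close enough to $c$, then $(Y,\Delta_Y+cM_Y)$ is g-lc and $t'=c$. A general fibre is then a witness for $c$.
\end{proof}

We now introduce the scales. Fix a non-principal ultrafilter on $\Nn$. For a set $A$, let ${}^*A$ be the set of sequences in $A$, two sequences being identified if they agree for almost all indices. Then ${}^*\Rr$ is an ordered field, and a diagonal argument shows that each of its countable subsets is bounded. Constant sequences are called \emph{standard}.

\medskip

\emph{Until the end of the proof of Theorem \ref{thm: main}, all numbers, varieties, pairs and divisors are sequences, and dimensions are standard.} Constructions are made term by term, and geometric properties are required for almost all terms. For example, a component of $B=(B_i)$ is a sequence of components of the $B_i$, and its coefficient is an element of ${}^*\Rr$.

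\begin{definition}
A \emph{scale} is a convex subring $\Oo\subsetneq{}^*\Rr$ containing $1$. We put $\mm\coloneqq\{0\}\cup\{x\neq0\mid1/x\notin\Oo\}$, and we let $\Qq_\Oo\subseteq\Oo$ be the field of fractions of ${}^*\Zz\cap\Oo$.
\end{definition}

The set $\mm$ is a non-zero convex ideal of $\Oo$, and $\Qq_\Oo\cap\mm=0$. The smallest scale consists of the bounded sequences, and for it $\Qq_\Oo=\Qq$. Another example is the set of sequences bounded by some standard power of a given unbounded sequence.

\medskip

Put $\delta=\frac1{2r}$. We say that $B$ is \emph{$c$-adapted} if each of its coefficients is at least $\delta$ or is an integer multiple of $c$. This holds if the coefficients lie in $\Phi\cup\Phi(c)$. Theorem \ref{thm: index} is used only through the next lemma.

\begin{lemma}\label{le: relation}
Let $\Oo$ be a scale. Let $(X,B+cM)$ be a Calabi--Yau pair on a $\Qq$-factorial klt Fano variety of Picard number one, where $c\notin\mm$ and $B$ is $c$-adapted. Suppose that no divisor $E$ over $X$ has $a(E,X,0)\in\mm$. Then the coefficients of $B$ that are at least $\delta$ form a list $b_1,\ldots,b_s$ of standard length, and
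\[
q=d_1b_1+\cdots+d_sb_s+dc
\]
for some $q,d_j,d\in{}^*\Zz\cap\Oo$ with $q,d_j>0$ and $d\geq0$. Moreover, $d>0$ if $M\not\equiv0$ or if $B$ has a component with coefficient less than $\delta$.
\end{lemma}
\begin{proof}
Theorem \ref{thm: components} gives $s\leq(\dim X+1)/\delta$. The numerical classes of $K_X$, $M$ and the components of $B$ generate a cyclic group. Let the Weil divisor $D$ be its ample generator, and write $-K_X\equiv qD$. The minimal log discrepancy of $X$ is not in $\mm$, so $q\in\Oo$ by Theorem \ref{thm: index}. The relation is $-K_X\equiv B+cM$, written in terms of $D$ and with all multiples of $c$ collected. Finally, $d_j\leq q/\delta$ and $d\leq q/c$.
\end{proof}

Let $V\subseteq\Oo$ be a $\Qq_\Oo$-vector space with $1\in V$ and $V\cap\mm=0$. Put
\[
\Gamma\coloneqq\{\beta-\eta\geq0\mid\beta\in V,\ 0\leq\eta\in\mm\},
\]
and call the elements of $\Gamma\setminus V$ \emph{deficient}. We have $\Gamma\cap\mm=\{0\}$. A combination of a standard number of elements of $\Gamma$, with positive coefficients in $\Qq_\Oo$, lies in $\Gamma$, and it is deficient as soon as one of the elements is. The numbers $1-\eta$ with $0<\eta\in\mm$ are deficient, and we call them \emph{large}.

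Let $0<c\in\Gamma$. A g-lc pair $(X,B+cM)$ is \emph{admissible} if $B$ is $c$-adapted and all its coefficients lie in $\Gamma$. A mark $G$ is \emph{deficient} if it is a component with deficient coefficient, or if $G=M\not\equiv0$ and $c$ is deficient.

\begin{lemma}\label{le: admissible}
A pair derived from an admissible pair with a deficient mark is admissible and has a deficient mark.
\end{lemma}
\begin{proof}
Consider a coefficient $\gamma=1-(1-\sigma)/m$ as in \eqref{eq: coefficients}. Counted with multiplicity, at most $1/\delta$ of the terms $b_j$ in $\sigma$ are at least $\delta$. The other terms add up to $k'c$, where $k'\leq1/c$ is an integer in $\Oo$. So $\sigma\in\Gamma$, and $\sigma$ is deficient if it involves the mark.

If $m\in\Oo$, then $\gamma\in\Gamma$, and $\gamma$ is deficient when $\sigma$ is. If $m\notin\Oo$, then $\gamma$ is large unless $\sigma=1$, and $1$ is not deficient. Finally, $\gamma\geq\frac12$ if $m\geq2$, and $\gamma=\sigma$ if $m=1$. So the new boundary is $c$-adapted.
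\end{proof}

The following is the ACC at the scale $\Oo$.

\begin{proposition}\label{prop: ACC at a scale}
Let $(X,B+cM)$ be an admissible pair.
\begin{enumerate}
\item If it is Calabi--Yau, then it has no deficient mark.
\item Suppose that it is g-klt and that $X$ is $\Qq$-factorial. Let $B+A$ be obtained from $B$ by raising some large coefficients to $1$. Then $(X,B+A+cM)$ is g-lc.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $n=\dim X$. Call an admissible Calabi--Yau pair with a deficient mark a \emph{counterexample}. We assume that there is none of dimension less than $n$.

\medskip

\noindent Step 1. We prove (2).

If it fails, the generalized lc threshold $s$ of $A$ lies in $(0,1)$. The pair $(X,B+sA+cM)$ is admissible, and its coefficients are less than $1$. So it has an exceptional g-lc place whose center lies in a component of $A$. The coefficient of this component is still large. Lemmas \ref{le: derived}(1) and \ref{le: admissible} give a counterexample of smaller dimension.

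\medskip

\noindent Step 2. We record two properties of the counterexamples of dimension $n$ whose underlying variety is $\Qq$-factorial and klt.

\begin{enumerate}
\item[(a)] If $\rho(X)=1$, then some divisor $E$ over $X$ has $a(E,X,0)\in\mm$.
\item[(b)] The pair is g-klt, and for any deficient mark $G$, a $(-G)$-MMP ends with a counterexample of Picard number one.
\end{enumerate}

If (a) failed, then Lemma \ref{le: relation} would show that the integer $q\in V$ is deficient. Property (a) excludes $n=1$. For $n\geq2$, property (b) follows from Lemmas \ref{le: derived}(2),(3) and \ref{le: admissible} and the induction hypothesis.

\medskip

\noindent Step 3. Given a counterexample of dimension $n$, we produce one of Picard number one with two large coefficients.

After a dlt modification, (b) gives a g-klt counterexample of Picard number one. By (a), there is an exceptional divisor $F_1$ whose generalized log discrepancy $a_1>0$ lies in $\mm$. Extract it. Its coefficient $1-a_1$ is large, so it is a deficient mark. By (b), a $(-F_1)$-MMP ends with a counterexample $X_1$ of Picard number one on which $F_1$ is a divisor.

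Repeat this on $X_1$. We get an extraction $\pi\colon Y\to X_1$ of a divisor $F_2$ with large coefficient $1-a_2$, and a $(-F_2)$-MMP $Y\dashrightarrow X_2$ with $\rho(X_2)=1$. As $\rho(Y)=2$, this MMP consists of flips followed by one divisorial contraction. We claim that it does not contract $F_1$.

By (2), the pair on $X_1$ stays g-lc when $a_1F_1$ is added. Hence $a_1\ord_{F_2}(\pi^*F_1)\leq a_2$. So on $Y$ the divisor $a_1F_1+a_2F_2$ is the sum of $\pi^*(a_1F_1)$ and an effective $\pi$-exceptional divisor, and its ample model is $Y\to X_1$. If $F_1$ were contracted on $X_2$, then the same argument, with the indices exchanged, would show that this ample model is $Y\dashrightarrow X_2$. The two maps contract different divisors, which contradicts the uniqueness of ample models. This proves the claim.

\medskip

\noindent Step 4. We finish the proof of (1).

On $X_2$, after possibly exchanging the indices, we have $F_1\equiv\lambda F_2$ with $0<\lambda\leq1$. Add $a_1F_1-\lambda a_1F_2$ to the boundary. The new pair is numerically trivial, and it is g-lc by (2). The coefficient $1-a_2-\lambda a_1$ of $F_2$ is large, so the new pair is a counterexample. But $F_1$ has coefficient $1$ in it, which contradicts (b).
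\end{proof}

\begin{proposition}\label{prop: standard part}
Let $\Oo$ be a scale and $c\in{}^*\cN_n$. There is a unique $\bar c\in\Qq_\Oo$ with $c-\bar c\in\mm$, and it satisfies $0\leq\bar c\leq c$.
\end{proposition}
\begin{proof}
Uniqueness and the inequality $\bar c\geq0$ follow from $\Qq_\Oo\cap\mm=0$. If $c=j/(rm)\in{}^*\cN_0$, then we take $\bar c=c$ when $m\in\Oo$, and $\bar c=0$ otherwise. So we may assume that $c$ has a witness. We have $c\in\Oo$, since $\cN_n$ is bounded.

Suppose that the assertion fails. If $c\in\Qq_\Oo+\mm$, then $c<\bar c$, and we put $V=\Qq_\Oo$. Otherwise, choose $0<\eta\in\mm$ and put $V=\Qq_\Oo+\Qq_\Oo\cdot(c+\eta)$; then $V\cap\mm=0$ because $c\notin\Qq_\Oo+\mm$. In both cases $c$ is a deficient element of $\Gamma$. The coefficients \eqref{eq: Phi(c)} have the form $1-(1-\sigma)/m$ with $\sigma=1-j/r+kc$. As in the proof of Lemma \ref{le: admissible}, they lie in $\Gamma$, and they are deficient when $k>0$. So the witness contradicts Proposition \ref{prop: ACC at a scale}(1).
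\end{proof}

The next result is the accumulation theorem at the scale $\Oo$. For the smallest scale it is the case $k=1$ of \cite[Corollary 3.7]{HL18}.

\begin{proposition}\label{prop: accumulation}
Let $\Oo$ be a scale, $n\geq1$ and $c\in{}^*\cN_n$. If $\bar c\neq c$, then $\bar c\in{}^*\cN_{n-1}$.
\end{proposition}
\begin{proof}
We use induction on $n$. The map $t\mapsto\bar t$ preserves ${}^*\cN_{n-1}$. This is clear for $n=1$, and it follows from the induction hypothesis otherwise. So it suffices to find an element of ${}^*\cN_{n-1}$ in $[\bar c,c]$. We may assume that $\bar c>0$. By Lemma \ref{le: N}(2), we may also assume that $c$ has a $\Qq$-factorial g-klt witness of dimension $n$ and Picard number one.

\medskip

\noindent Step 1. We find a $\Qq$-factorial g-klt Calabi--Yau pair $(X,B+cM)$ of dimension $n$ and a Mori fibre space $X\to Z$ such that
\begin{itemize}
\item each coefficient of $B$ is large, or is of the form \eqref{eq: Phi(c)} with $k\geq0$ and $k,m\in\Oo$, and
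\item some component with large coefficient is ample over $Z$.
\end{itemize}

The witness has the first property, since $k\leq1/c$ and since a coefficient with $m\notin\Oo$ is large. If it has a large coefficient, we let $Z$ be a point. Suppose that it has none. Then some divisor $E$ over it has $a(E,X,0)\in\mm$. Indeed, otherwise Lemma \ref{le: relation} gives $q=\beta_0+\beta_1c$ with $\beta_0,\beta_1\in\Qq_\Oo$ and $\beta_1>0$, so that $c=\bar c$. Extract $E$ and run a $(-E)$-MMP.

\medskip

\noindent Step 2. We raise the large coefficients to $1$ and adjust $c$.

Obtain $B(t)$ from $B$ by replacing the large coefficients by $1$, and replacing $c$ by $t$ in the others. (The number of large coefficients is standard, by Theorem \ref{thm: components} and the construction.) The divisor $A\coloneqq B(c)-B$ is ample over $Z$. Let $H$ be the derivative of $B(t)+tM$ with respect to $t$. It is nef over $Z$, and
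\[
K_X+B(t)+tM\equiv A-(c-t)H.
\]
Take $V=\Qq_\Oo$. The pair $(X,B(\bar c)-A+\bar cM)$ is admissible and g-klt. By Proposition \ref{prop: ACC at a scale}(2), the pair $(X,B(\bar c)+\bar cM)$ is g-lc.

Suppose that $A-(c-\bar c)H$ is ample over $Z$. Then it is numerically equivalent over $Z$ to $sA$ for some $0<s\leq1$. The restriction of $(X,B(\bar c)-sA+\bar cM)$ to a general fibre is an admissible Calabi--Yau pair with a large coefficient. This contradicts Proposition \ref{prop: ACC at a scale}(1). Therefore $H$ is ample over $Z$, and $K_X+B(t)+tM\equiv_Z0$ for some $t\in[\bar c,c]$.

\medskip

\noindent Step 3. We lower the dimension.

If $(X,B(t)+tM)$ is not g-lc, then Lemma \ref{le: N}(3) gives an element of ${}^*\cN_{n-1}$ in $[\bar c,t)$. If it is g-lc, then its restriction to a general fibre is a witness for $t$, because $H$ is ample over $Z$. This witness has a coefficient $1$, because $A$ is ample over $Z$. So $t\in{}^*\cN_{n-1}$ by Lemma \ref{le: N}(1).
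\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Lemma \ref{le: N}(4), it suffices to show that $\cN_n\subseteq E_{n+1,N}$ for some $N$. We use induction on $n$, starting from $\cN_0\subseteq\Sigma_r$. If the inclusion fails for every $N$, choose for each $i$ an element of $\cN_n\setminus E_{n+1,i}$. These define an element $c\in{}^*\cN_n$ which lies in ${}^*E_{n+1,N}$ for no standard $N$.

We define scales $\Oo_0\subseteq\Oo_1\subseteq\cdots$, and write $c_k$ for the number $\bar c$ at the scale $\Oo_k$. Let $\Oo_0$ be the smallest scale. Then $c_0$ is a standard rational number, so it lies in some $\Sigma_N$, and hence $c_0\neq c$. Whenever $c_k\neq c$, let $\Oo_{k+1}$ consist of the numbers bounded in absolute value by a standard power of $1/(c-c_k)$. It contains $\Oo_k$, since $1/(c-c_k)\notin\Oo_k$.

This process stops. Otherwise $\Oo=\bigcup\Oo_k$ is a scale, because it has a countable cofinal subset. The number $\bar c$ at this scale lies in some $\Qq_{\Oo_k}$, and then $\bar c=c_k$ by uniqueness at the scale $\Oo_k$. But $c-c_k$ is a unit of $\Oo$, which is a contradiction.

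So $c_k<c=c_{k+1}$ for some $k$. Then $c-c_k$ lies in $\Qq_{\Oo_{k+1}}$. This means that $c-c_k=p/q$ with $q\leq(p/q)^{-N}$ for a standard $N$, and hence $c-c_k\in{}^*\Sigma_N$. By Proposition \ref{prop: accumulation} and the induction hypothesis, $c_k\in{}^*\cN_{n-1}\subseteq{}^*E_{n,N}$ after enlarging $N$. Thus $c\in{}^*E_{n+1,N}$, contrary to the choice of $c$.
\end{proof}

We return to ordinary numbers and varieties. Recall from \cite{How01} that the log canonical threshold of a monomial ideal is $1/v$, where $v$ is the least number such that $v\mathbf 1=(v,\ldots,v)$ lies in the Newton polyhedron. In particular, thresholds add when one takes the sum of monomial ideals in disjoint sets of variables.

\begin{lemma}\label{le: monomial}
Each non-zero element of $\Sigma_N$ is the log canonical threshold of a monomial ideal in a number of variables bounded in terms of $N$.
\end{lemma}
\begin{proof}
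Let the element be $p/q$ with $p\leq Nq^{1-1/N}$, and put $v=q/p$, so that $q\leq(Nv)^N$. The ideal $(x_1^q,\ldots,x_p^q)$ has threshold $p/q$. This settles the case $p=1$, and also the case $v<6$, where $p$ is bounded.

Otherwise, put $\beta=\lfloor v/2\rfloor-1\geq2$. Let $k\geq1$ be the largest integer with $s\coloneqq1+\beta+\cdots+\beta^{k-1}<p$. Then
\[
\beta^{k-1}<q\leq(Nv)^N\leq(4N\beta)^N,
\]
so $k$ is bounded in terms of $N$. Since $1\leq p-s\leq\beta^k$, we can write $p-s=\sum_{i<k}d_i\beta^i$ with integers $0\leq d_i\leq\beta$. Consider the weights
\[
w=(1,\beta,\ldots,\beta^{k-1},p-s)\in\Nn^{k+1},
\]
whose sum is $p$. Let $e_0,\ldots,e_k$ be the standard basis. The hyperplane $\langle w,\cdot\rangle=q$ contains $v\mathbf 1$ and the lattice point $qe_0$. Its direction is spanned by the integer vectors
\[
\beta e_i-e_{i+1}\quad(0\leq i\leq k-2),\qquad e_k-\sum_{i<k}d_ie_i.
\]
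So $v\mathbf 1$ lies in a lattice parallelepiped in this hyperplane with these edges. Each coordinate of each vertex differs from $v$ by at most $2\beta+1\leq v$, so the vertices are exponents of monomials. The Newton polyhedron of the ideal generated by these monomials contains $v\mathbf 1$ and lies in the half-space $\langle w,\cdot\rangle\geq q$. Hence the threshold is $1/v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: characterization}]
The implications (4)$\Rightarrow$(2) and (5)$\Rightarrow$(1) are trivial. The implication (1)$\Rightarrow$(3) is Theorem \ref{thm: main}, and (3)$\Rightarrow$(4) follows from Lemma \ref{le: monomial}.

For (2)$\Rightarrow$(3), let $c$ be the threshold of an ideal on an $n$-dimensional lc pair, which we may take to be affine. Let $D$ be the sum of the divisors of $n+1$ general elements of the ideal. Its threshold is $\min\{1,c/(n+1)\}$, and it is less than $1$ by Theorem \ref{thm: components}. So $c/(n+1)\in\LCT_n(\Phi_r)\subseteq\LCT_{n+1}(\Phi_r)$. We conclude by Theorem \ref{thm: main}, since $(n+1)\Sigma_N\subseteq\Sigma_{(n+1)N}$.

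For (4)$\Rightarrow$(5), let $c$ be the threshold of a monomial ideal in $n$ variables. By Carath\'eodory's theorem, we may assume that the ideal has $n$ generators, possibly repeated. Let $A$ be the matrix whose rows are their exponents. By linear programming duality,
\[
c=\min\Big\{\sum u_i\ \Big|\ u\in\Rr^n_{\geq0},\ Au\geq\mathbf 1\Big\}.
\]
Let $P$ be the set of points of $\Rr^n_{\geq0}$ that are coordinatewise at most some convex combination of the columns of $A$. It is a lattice polytope. No row of $A$ vanishes, so $P$ contains $0$ and the standard basis vectors. Let $X$ be given by a smooth projective refinement of the normal fan of $P$, and let $M$ be the nef and big Cartier divisor with polytope $P$. Let $D_1,\ldots,D_n$ be the toric divisors of the coordinate facets, and let $\Delta$ be the sum of all the other toric divisors. Then $K_X+\Delta=-\sum D_i$, so the polytope of $K_X+\Delta+tM$ is $\{y\in tP\mid y\geq\mathbf 1\}$. It is non-empty exactly when $t\geq c$. Hence $\pet(X,\Delta;M)=c$.
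\end{proof}

\subsection{An application}\label{subsec: application}

Once Theorem \ref{thm: main} is known, estimates on the distribution of thresholds reduce to the pigeonhole principle.

\begin{proof}[Proof of Proposition \ref{prop: gaps}]
Put $k=n+1$, take $N$ from Theorem \ref{thm: main}, and fix an integer $\kappa$ that is large in terms of $k$ and $N$. Let $Q_0\geq2$, and write $c\in S$ as $\sum_{j=1}^kp_j/q_j$ with $p_j\leq Nq_j^{1-1/N}$. Among the $k+1$ numbers $Q=Q_0^{\kappa^i}$ with $0\leq i\leq k$, there is one such that no $q_j$ lies in $(Q,Q^\kappa]$. Let $h$ be the sum of the terms with $q_j\leq Q$. Its denominator is at most $Q^k$, and
\begin{equation}\label{eq: head}
0\leq c-h\leq kNQ^{-\kappa/N}\leq Q^{-2k-2}.
\end{equation}

For (1), take $Q_0=q$. If $c<p/q$, then $h<p/q$, so $p/q-h\geq Q^{-k-1}$. By \eqref{eq: head},
\[
\frac pq-c\geq Q^{-k-2}\geq q^{-(k+2)\kappa^k}.
\]

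For (2), define $Q_0$ by $Q_0^{(2k+2)\kappa^k}=1/\delta$. For each of the $k+1$ values of $Q$, there are $O(Q^{2k})$ possible values of $h$. By \eqref{eq: head}, each of them accounts for an interval of length at most $3Q^{-2k-2}$ in the $\delta$-neighborhood of $S$. So this neighborhood has measure $O(Q_0^{-2})$, and $Q_0^{-2}$ is a fixed positive power of $\delta$.
\end{proof}

\end{document}
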